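\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}\newcommand{\HH}{\mathbb H}\newcommand{\FF}{\mathbb F}
\newcommand{\vp}{\varphi}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hess}{Hess}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

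\title[The classification of complete ERP $G_2$-structures]{The classification of complete ERP $G_2$-structures with bounded scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify complete extremally Ricci pinched (ERP) closed $G_2$-structures with bounded scalar curvature, assuming no symmetry. Up to coverings and scaling, they correspond to the complete maximal spacelike $3$-submanifolds of the pseudo-hyperbolic space $\HH^{3,2}$. The compact ones are finitely covered by bundles of flat coassociative tori. We construct infinitely many compact examples which are not locally homogeneous, and show that Bryant's homogeneous example has no compact quotient.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\vp$ be a closed $G_2$-structure on a connected $7$-manifold $M$, that is, a closed positive $3$-form, and let $g$ be its metric. The failure of $\vp$ to be parallel is measured by the torsion $2$-form $\tau$, defined by $d\ast\vp=\tau\wedge\vp$. When $M$ is compact, Bryant \cite[Corollary 3]{B} proved that $\int_M\scal^2\le 3\int_M|\Ric|^2$, with equality exactly when
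\begin{equation}\label{ERP}
d\tau=\tfrac16|\tau|^2\vp+\tfrac16\ast(\tau\wedge\tau).
\end{equation}
Solutions of \eqref{ERP}, compact or not, are called \emph{extremally Ricci pinched} (ERP). We always exclude the trivial case $\tau\equiv0$.

The first examples were homogeneous \cite{B,L,LN1}. Lauret and Nicolini \cite{LN2} showed that, up to equivalence and scaling, exactly five ERP structures are left-invariant on a Lie group. Ball \cite{Ba} then proved that these are the only homogeneous ones. Beyond the homogeneous case, the following was known.
\begin{enumerate}[{\small$\bullet$}]
\item If $M$ is compact, then $\tau^3=0$ and $M$ carries two orthogonal foliations, one associative and one coassociative \cite{B}.
\item When $\tau^3=0$, the local geometry is governed by three tensors $A,N,S$, and each of them can be nonzero. The structures with $A=N=0$ (\emph{type $S$}) come from maximal submanifolds of a quadric in $\RR^{3,3}$, and they include a complete inhomogeneous example \cite{Ba}.
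\item Two of the five homogeneous examples were given compact quotients in \cite{KL,Ba}. As noted recently by Kennon \cite{K}, all known compact examples are locally homogeneous.
\end{enumerate}

In this paper we replace homogeneity by completeness and a bound on the scalar curvature. This covers all homogeneous and all compact ERP structures. Two $G_2$-structures are \emph{equivalent} if one is the pull-back of the other by a diffeomorphism.

Put $\mu=dx^{1234}$ and give $\Lambda^2(\RR^4)^*$ the inner product of signature $(3,3)$ defined by $\alpha\wedge\beta=2\la\alpha,\beta\ra\mu$. The group $\SL_4(\RR)$ acts on the quadric
$$
\HH^{3,2}:=\{\alpha\in\Lambda^2(\RR^4)^*:\la\alpha,\alpha\ra=-1\}.
$$
Let $\mathcal M$ be the set of connected, complete, spacelike $3$-submanifolds $L\subset\HH^{3,2}$ which are \emph{maximal}, i.e.\ have zero mean curvature. For $L\in\mathcal M$, let $F$ be the tautological $2$-form on $L\times\RR^4$, $F_{(y,x)}=y$. Ball's construction (see Example \ref{model}) gives the ERP structure
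\begin{equation}\label{phiL}
\vp_L:=\vol_L+dF \qquad\text{on } L\times\RR^4 .
\end{equation}

\begin{theorem}\label{main}
Let $(M,\vp)$ be a complete ERP $G_2$-structure with bounded scalar curvature. Then, up to scaling, its universal cover is equivalent to $(L\times\RR^4,\vp_L)$ for some $L\in\mathcal M$. Conversely, each $\vp_L$ is a complete ERP structure with $\scal=-9$, and $\vp_L,\vp_{L'}$ are equivalent if and only if $L'\in\SL_4(\RR)\cdot L$.
\end{theorem}

In Ball's terminology, the hypotheses force $\tau^3=0$ and $A=N=0$. The set $\mathcal M$ is completely understood: by Seppi, Smith and Toulisse \cite[Theorem A]{SST}, taking the asymptotic boundary identifies $\mathcal M/\pm1$ with the space of non-negative $2$-spheres in the projectivized null cone of $\RR^{3,3}$. Replacing $L$ by $-L$ replaces $\vp_L$ by $-\vp_L$. Hence, up to equivalence, scaling and sign, the simply connected structures in Theorem \ref{main} are classified by the $\SL_4(\RR)$-orbits of such spheres.

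Let $G_L\subset\SL_4(\RR)$ denote the stabilizer of $L$.

\begin{theorem}\label{compact}
Up to equivalence and scaling, the compact ERP $G_2$-structures are exactly the quotients $\Pi\backslash(L\times\RR^4,\vp_L)$, where $L\in\mathcal M$ and $\Pi\subset G_L\ltimes\RR^4$ is a torsion-free subgroup such that
\begin{enumerate}[(i)]
\item $\Pi\cap\RR^4=c\,\ZZ^4$ for some $c>0$;
\item the projection $\Gamma\subset\SL_4(\ZZ)$ of $\Pi$ to $G_L$ acts cocompactly on $L$.
\end{enumerate}
In particular, each of them is finitely covered by a bundle of flat coassociative $4$-tori over a closed aspherical $3$-manifold.
\end{theorem}

\begin{theorem}\label{examples}
There are infinitely many compact ERP $G_2$-structures which are not locally homogeneous and whose universal covers are pairwise inequivalent, even up to scaling. They live on $T^4$-bundles over closed hyperbolic $3$-manifolds.
\end{theorem}

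Theorem \ref{main} follows from Example \ref{model} and Propositions \ref{equiv}, \ref{cube} and \ref{typeS}. Theorems \ref{compact} and \ref{examples} are proved in Sections \ref{compact-sec} and \ref{ex-sec}. We add some consequences and comments.

\begin{enumerate}[{\small$\bullet$}]
\item Every structure in Theorem \ref{main} has constant scalar curvature, and its universal cover is diffeomorphic to $\RR^7$.
\item That cover is a steady Laplacian soliton and an expanding Ricci soliton. Indeed, $V=\frac32\sum x^i\partial_{x^i}$ satisfies $\Delta\vp_L=\mathcal L_V\vp_L$ and $\Ric=-3g+\mathcal L_Vg$. This was known on Lie groups \cite{LN1} and, for the Laplacian flow, in type $S$ \cite{Ba}.
\item $\Aut(\vp_L)=G_L\ltimes\RR^4$. The five structures of \cite{LN2} therefore correspond to the $L$ on which $G_L$ is transitive.
\item Bryant's example on $(\SL_2(\CC)\ltimes\CC^2)/\mathrm{SU}(2)$ is often quoted as having a compact quotient (see e.g.\ \cite{LN2,KL,Ba}). It has none, by Corollary \ref{noBryant}.
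\item In Theorem \ref{main} it is enough that $|\scal|=o(r^{2/5})$, where $r$ is the distance to a point. We have not been able to remove this growth condition. It is used only to prove that $\tau^3=0$.
\end{enumerate}

\section{Preliminaries}\label{preli}

A coframe is \emph{adapted} if
$$
\vp=e^{127}+e^{347}+e^{567}+e^{135}-e^{146}-e^{236}-e^{245}=e^7\wedge\omega+\rho^+,
$$
where $\omega=e^{12}+e^{34}+e^{56}$ and $\rho^++i\rho^-=(e^1+ie^2)\wedge(e^3+ie^4)\wedge(e^5+ie^6)$. Then $\ast\vp=\frac12\omega^2-e^7\wedge\rho^-$. For closed $\vp$, each point has an adapted coframe in which
\begin{equation}\label{normal}
\tau=a_1e^{12}+a_2e^{34}+a_3e^{56},\qquad a_1+a_2+a_3=0 .
\end{equation}
Let $S(X,Y):=\la\iota_X\tau,\iota_Y\tau\ra$, so that $0\le S\le|\tau|^2g$. By \cite[Remark 13]{B}, every ERP structure satisfies
\begin{equation}\label{Bryant}
d(\tau^3)=0,\qquad d|\tau|^2=\tfrac29\ast(\tau^3),\qquad \Ric=-\tfrac16|\tau|^2g+\tfrac13S .
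\end{equation}
In particular, $|\tau|^2=-2\scal$ is a harmonic function.

We also use the standard Ricci formulas for a metric $g_B+\sum k_{ij}dz^idz^j$ on $B\times\RR^n$, where $k$ depends only on the point of $B$ and $\det k$ is constant:
\begin{equation}\label{KK}
\Ric|_{\RR^n}=-\tfrac12k\dive(k^{-1}\nabla k),\qquad
\Ric(v,v)=\Ric_B(v,v)-\tfrac14\tr\big((k^{-1}\partial_vk)^2\big)
\end{equation}
for $v\in TB$. Note that $\dive(k^{-1}\nabla k)=0$ says that $k$ is a harmonic map into $\SL_n(\RR)/\SO(n)$.

Put $\omega_7=e^{12}+e^{56}$, $\omega_3=e^{26}-e^{15}$ and $\omega_4=e^{16}+e^{25}$. Suppose that $\vp$ is given in coordinates $(y,x)\in\RR^3\times\RR^4$, and that there are a $2$-form $F$ and adapted coframes with
\begin{equation}\label{split}
e^{347}=dy^{123},\quad e^{1256}=dx^{1234}=\mu,\quad F=e^{12}-e^{56},\quad dF=\sum_{a=3,4,7}e^a\wedge\omega_a .
\end{equation}
Then $\vp=dy^{123}+dF$ and $d_xF=0$. The forms $\Omega_a:=\partial F/\partial y^a$ are self-dual on each slice $\{y\}\times\RR^4$, and
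$$
\la\Omega_a,\Omega_b\ra=h_{ab}:=g(\partial_{y^a},\partial_{y^b}),\qquad \det h=1 .
$$
With $\nu_a:=\iota_{\partial_{y^a}}dy^{123}$ we have $\ast\vp=\mu+\sum h^{ab}\nu_a\wedge\Omega_b$, and so
\begin{equation}\label{dpsi}
d\ast\vp=\sum\nu_a\wedge d_x(h^{ab}\Omega_b)+dy^{123}\wedge\Delta_hF,
\qquad \Delta_hF=\sum\partial_{y^a}(h^{ab}\Omega_b).
\end{equation}

\begin{example}\label{model}
(Ball \cite{Ba}, based on the ansatz of Baraglia \cite{Bar}.) Let $L\in\mathcal M$ and $y\in L$. The positive $3$-plane $T_yL$ is the space of self-dual forms of a unique inner product $g_y$ on $\RR^4$ with volume form $\mu$, and $y$ is anti-self-dual. Choose an oriented $g_y$-orthonormal coframe $e^1,e^2,e^5,e^6$ with $y=e^{12}-e^{56}$. Let $e_3,e_4,e_7\in T_yL$ be the vectors $\omega_3,\omega_4,\omega_7$, and orient $L$ by $\vol_L=e^{347}$; this does not depend on the choice.

Then \eqref{phiL} is a closed $G_2$-structure of the form \eqref{split}, with metric $g_L+g_y$. This metric is complete, since $L$ is complete and $g_y$ does not depend on $x$. Maximality means that $\Delta_LF=3F$, so \eqref{dpsi} gives $d\ast\vp_L=3F\wedge\vp_L$. Thus $\tau=3F$, $|\tau|^2=18$ and $\ast(\tau\wedge\tau)=-18\vol_L$, and \eqref{ERP} holds.
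\end{example}

A complete connected spacelike $3$-manifold immersed in $\HH^{3,2}$ is properly embedded and diffeomorphic to $\RR^3$. Indeed, its orthogonal projection to a positive $3$-plane does not decrease lengths, so it is a covering map. Hence $G_L$ is closed. It acts properly on $L$, because $y\mapsto g_y$ is an equivariant map to $\SL_4(\RR)/\SO(4)$.

\begin{proposition}\label{equiv}
The equivalences from $\vp_L$ to $\vp_{L'}$ are the maps $(y,x)\mapsto(A\cdot y,Ax+b)$ with $A\in\SL_4(\RR)$, $A\cdot L=L'$ and $b\in\RR^4$.
\end{proposition}

\begin{proof}
These maps are clearly equivalences. Conversely, an equivalence preserves $g$ and $F=\tau/3$. So it preserves $\mu=-\frac12F^2$, the kernel of $F$ and its orthogonal complement, and it has the form $(f_1(y),f_2(x))$. The map $f_2$ is an isometry between two constant metrics and preserves $\mu$, so $f_2(x)=Ax+b$ with $\det A=1$. Invariance of $F$ gives $f_1(y)=A\cdot y$.
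\end{proof}

\section{Case $\tau^3\neq0$}\label{cube-sec}

We show in this section that this case does not occur under the hypotheses of Theorem \ref{main}. Put $u:=|\tau|^2$ and $t:=\frac34|du|$. By \eqref{Bryant}, $t$ vanishes exactly where $\tau^3$ does. The key is the following local inequality, in which $S$ is viewed as an endomorphism.

\begin{lemma}\label{ineq}
For any ERP structure, on the open set $\{t>0\}$,
$$
t\dive\big(t^{-2}S\nabla t\big)+\frac{3}{4t}\la\nabla t,\nabla u\ra\ \ge\ \frac{8t^2}{9u}.
$$
\end{lemma}

\begin{proof}
By \eqref{Bryant}, $du=\frac43a_1a_2a_3e^7$ in a coframe as in \eqref{normal}. Changing the signs of $e^2,e^4,e^6,e^7$ if necessary, we may assume that
$$
t=a_1a_2a_3,\qquad du=\tfrac43t\,e^7 .
$$
Thus $e^7,\omega,\rho^\pm$ and $v:=\omega^3/6$ are smooth, and they define an $\mathrm{SU}(3)$-structure on each level set $N$ of $u$. The other $e^i$ are only used pointwise. Write $\kappa_1=e^{12}$, $\kappa_2=e^{34}$, $\kappa_3=e^{56}$, and let $(i,j,k)$ run over the cyclic permutations of $(1,2,3)$. Then
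$$
a_ja_k=t/a_i=a_i^2-u/2,\qquad \textstyle\sum a_ja_k=-u/2,\qquad \sum a_i^4=u^2/2 .
$$
Define $T$ on $TN$ by $\tau=\omega(T\cdot,\cdot)$, so that $S=T^2$ there, and put $\sigma:=\omega(T^{-1}\cdot,\cdot)=\sum\kappa_i/a_i$.

\emph{Step 1: a closed $2$-form.} For a form $\alpha$ with $\iota_{e_7}\alpha=0$, write $d\alpha=d_N\alpha+e^7\wedge\alpha'$, where $\alpha'=\mathcal L_{e_7}\alpha$, and put $D\alpha:=t\,d_N(\alpha/t)$. Since $t\,e^7$ is closed,
$$
d(e^7\wedge\alpha)=-e^7\wedge D\alpha,\qquad (d_N\alpha)'=D\alpha' .
$$
Also, $D(\iota_Zv)=(\dive Z)v$ for $Z$ tangent to $N$, the divergence being that of $M$. The equations $d\vp=0$, $d\ast\vp=\tau\wedge\vp$ and \eqref{ERP} give
\begin{gather}
d_N\rho^+=0,\qquad (\rho^+)'=D\omega,\qquad \omega\wedge\omega'+D\rho^-=\tau\wedge\omega,\label{e1}\\
d_N\tau=\tfrac u6\rho^+,\qquad \tau'=\tfrac13\textstyle\sum a_i^2\kappa_i=\tfrac t3\sigma+\tfrac u6\omega.\label{e2}
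\end{gather}
Differentiating the first equation in \eqref{e2} along $e_7$, we get $D\tau'=\frac29t\rho^++\frac u6D\omega$. By the second one, this means that
\begin{equation}\label{e3}
d_N\sigma=\tfrac23\rho^+ .
\end{equation}
Differentiating once more, we find that $\beta:=\sigma'-\frac23\omega$ satisfies $D\beta=0$. If $2$-forms are regarded as maps $TN\to T^*N$, then $\sigma=\omega\tau^{-1}\omega$ and $\tau'=\frac13\omega T^2$. Therefore
\begin{equation}\label{beta}
\beta=\omega'(T^{-1}\cdot,\cdot)+\omega'(\cdot,T^{-1}\cdot)-\omega .
\end{equation}

\emph{Step 2: the components of $\omega'$.} At a point, write
$$
\omega'=\textstyle\sum y_i\kappa_i+\sum n_i+\iota_V\rho^+,\qquad Y:=\sum y_i,
$$
where $n_i$ is a $(1,1)$-form with one leg in the plane of $\kappa_j$ and one in the plane of $\kappa_k$. From $\tau^3=t\omega^3$ and $d(\tau^3)=0$ we get $t'=-tY$.

The form $d_N\rho^-$ has type $(2,2)$, because $d_N\rho^+=0$. Moreover, $\omega\wedge\iota_V\rho^+=V^\flat\wedge\rho^-$. Splitting the last equation in \eqref{e1} into types, we obtain
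$$
V^\flat=d_Nt/t,\qquad d_N\rho^-=\omega\wedge\big(\tau-\textstyle\sum y_i\kappa_i-\sum n_i\big).
$$
Hence
\begin{equation}\label{e4}
\kappa_i\wedge d_N\rho^-=-p_i\,v,\qquad n_i\wedge d_N\rho^-=|n_i|^2v,\qquad p_i:=Y-y_i+a_i .
\end{equation}
Now apply $d_N$ to $\tau\wedge\rho^-=0$ and $\sigma\wedge\rho^-=0$. Using \eqref{e2}, \eqref{e3} and $\rho^+\wedge\rho^-=4v$, we get $\sum a_ip_i=2u/3$ and $\sum p_i/a_i=8/3$. Equivalently,
\begin{equation}\label{e5}
\textstyle\sum a_iy_i=u/3,\qquad \sum a_ja_ky_i=t/3-uY/2 .
\end{equation}

\emph{Step 3: a divergence identity.} Since $1/a_j+1/a_k=-a_i^2/t$, formula \eqref{beta} reads
$$
\beta=\sum\Big(\frac{2y_i}{a_i}-1\Big)\kappa_i-\frac1t\sum a_i^2n_i-\frac1t\,\iota_{SV}\rho^+ .
$$
As $\iota_Z\rho^+\wedge\rho^-=2\iota_Zv$, it follows that $\beta\wedge\rho^-=-2t^{-2}\iota_{S\nabla t}v$. On the other hand, $D\beta=0$ gives $D(\beta\wedge\rho^-)=\beta\wedge d_N\rho^-$. By \eqref{e4},
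\begin{equation}\label{e6}
2t\dive\big(t^{-2}S\nabla t\big)=E+\sum a_i^2|n_i|^2,\qquad E:=t\sum\Big(\frac{2y_i}{a_i}-1\Big)p_i .
\end{equation}

\emph{Step 4: a lower bound for $E$.} By \eqref{e5},
$$
E=\tfrac23tY-uY^2-2\textstyle\sum a_ja_ky_i^2 .
$$
Put $z_i:=y_i-(Y+a_i)/3$. Then \eqref{e5} gives
$$
\textstyle\sum z_i=\sum a_iz_i=0,\qquad \sum a_ja_kz_i=-(2t+uY)/3 .
$$
The first two equations show that $z$ is a multiple of $(a_2-a_3,a_3-a_1,a_1-a_2)$, whence $\sum a_ja_kz_i^2=-\frac u3|z|^2$. Substituting,
$$
E=\tfrac29tY-\tfrac49uY^2+\tfrac23u|z|^2 .
$$
Since $\sum(a_ja_k+u/6)^2=u^2/6$, the Cauchy--Schwarz inequality gives $(2t+uY)^2/9\le u^2|z|^2/6$. Therefore
$$
E\ge2tY+\frac{16t^2}{9u}=-2t'+\frac{16t^2}{9u}.
$$
The lemma follows from \eqref{e6}, because $t'=\frac3{4t}\la\nabla t,\nabla u\ra$.
\end{proof}

\begin{proposition}\label{cube}
Let $(M,\vp)$ be a complete ERP structure, and let $B_R$ be the ball of radius $R$ about a fixed point. If $\sup_{B_R}|\scal|=o(R^{2/5})$, then $\tau^3=0$ and $|\tau|$ is constant.
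\end{proposition}

\begin{proof}
Let $p\ge4$ be an even integer. Since $t^2$ is smooth, so is the vector field
$$
Z:=t^{p-1}S\nabla t+\tfrac3{4p}t^p\nabla u .
$$
Put $K:=1+\sup_{B_{2R}}u$. By Lemma \ref{ineq} and $\Delta u=0$, on $B_{2R}$ we have
$$
\dive Z\ge\frac{8}{9K}t^{p+2}+(p+1)t^{p-2}S(\nabla t,\nabla t),
$$
both sides being zero where $t=0$.

Take a Lipschitz cutoff $\chi$ which is $1$ on $B_R$ and $0$ outside $B_{2R}$, with $|\nabla\chi|\le1/R$. Multiply by $\chi^{p+2}$ and integrate by parts. The cross term is absorbed by means of
$$
(p+2)\chi^{p+1}t^{p-1}|S(\nabla\chi,\nabla t)|\le(p+1)\chi^{p+2}t^{p-2}S(\nabla t,\nabla t)+p\,\chi^pt^pS(\nabla\chi,\nabla\chi).
$$
With $f:=\chi t$, we obtain
$$
\frac8{9K}\int f^{p+2}\le\frac{pK}{R^2}\int f^p+\frac2R\int f^{p+1}.
$$
Let $m^{p+2}$ be the average of $f^{p+2}$ over $B_{2R}$. H\"older's inequality gives $\frac{8}{9K}m^2\le pK/R^2+2m/R$. So $m\le CK\sqrt p/R$, where $C$ denotes a universal constant.

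By \eqref{Bryant}, $\Ric\ge-K/6$ on $B_{2R}$, so Bishop's inequality gives $\vol(B_{2R})\le Ce^{2R\sqrt K}$. For $R\ge4$, choose $p$ between $R\sqrt K$ and $R\sqrt K+2$. Then
$$
\|t\|_{L^{p+2}(B_R)}\le\vol(B_{2R})^{1/(p+2)}\,m\le CK^{5/4}R^{-1/2}.
$$
As $R\to\infty$, the right-hand side tends to $0$ and $p\to\infty$. Hence $t\equiv0$.
\end{proof}

\begin{remark}
Lemma \ref{ineq} is an equality when $t=u^{2/3}$, which corresponds to cubic growth of $u$. Removing the growth condition altogether therefore seems to require a further identity.
\end{remark}

\section{Case $\tau^3=0$}\label{zero-sec}

Here we prove that completeness forces the structure to be one of those in Example \ref{model}. We need a noncompact version of the four-dimensional Ricci-flat case of Sekigawa's theorem \cite{Se}. Under the extra assumptions of maximal volume growth and $L^2$ curvature, this is due to Ghosh \cite[Theorem 1.16]{G}.

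\begin{lemma}\label{Goldberg}
Let $X$ be a complete oriented Ricci-flat $4$-manifold, and let $\eta$ be a closed self-dual $2$-form with $|\eta|^2=2$. Then $\eta$ is parallel and the self-dual Weyl tensor $W^+$ vanishes.
\end{lemma}

\begin{proof}
Locally, choose an oriented orthonormal coframe such that $\eta=\eta_1$, where
$$
\eta_1=e^{12}+e^{34},\qquad\eta_2=e^{13}+e^{42},\qquad\eta_3=e^{14}+e^{23}.
$$
For cyclic $(i,j,k)$, write $\nabla\eta_i=\alpha_k\otimes\eta_j-\alpha_j\otimes\eta_k$. The curvature forms $R_i=d\alpha_i+\alpha_j\wedge\alpha_k$ satisfy $dR_i=R_j\wedge\alpha_k-\alpha_j\wedge R_k$. Since $\Ric=0$, we have $R_i=\sum w_{ij}\eta_j$, where the symmetric trace-free matrix $w$ is a fixed nonzero multiple of $W^+$.

At a given point we may assume that $\alpha_2=c\,e^1$, by rotating the coframe without changing the $\eta_i$. Then $d\eta_1=0$ gives $\alpha_3=-c\,e^2$. Hence, everywhere,
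$$
\alpha_2\wedge\eta_2+\alpha_3\wedge\eta_3=0,\qquad \alpha_2\wedge\alpha_3\wedge\eta_i=-\delta_{1i}\,c^2\vol .
$$
The exterior derivative of the first identity is
$$
R_2\wedge\eta_2+R_3\wedge\eta_3+2\alpha_2\wedge\alpha_3\wedge\eta_1=0 .
$$
So $w_{22}+w_{33}=c^2$, that is, $w_{11}=-c^2$.

The $3$-form $\gamma:=\alpha_2\wedge R_2+\alpha_3\wedge R_3$ is invariant under rotations of $(\eta_2,\eta_3)$, so it is globally defined. We compute
$$
d\gamma=R_2^2+R_3^2+2\alpha_2\wedge\alpha_3\wedge R_1=f\vol,\qquad f:=|R_2|^2+|R_3|^2+2c^4 .
$$
Note that $|\gamma|\le Cf^{3/4}$. Let $\chi$ be a cutoff as in Proposition \ref{cube}. Since $\vol(B_{2R})\le CR^4$, the integrals $\int|d\chi|^4$ are bounded independently of $R$. By Stokes' theorem and H\"older's inequality,
$$
\int\chi^4f\le C\int\chi^3|d\chi|f^{3/4}\le C\Big(\int_{B_{2R}\setminus B_R}\chi^4f\Big)^{3/4}.
$$
This shows first that $\int_Xf<\infty$ and then, letting $R\to\infty$, that $f=0$. Thus $c=0$ and $w=0$.
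\end{proof}

\begin{proposition}\label{typeS}
Every complete, simply connected ERP structure with $\tau^3=0$ is equivalent up to scaling to $\vp_L$ for some $L\in\mathcal M$.
\end{proposition}

\begin{proof}
By \eqref{Bryant}, $|\tau|$ is a nonzero constant, and we scale so that $|\tau|^2=18$. Then $F:=\tau/3$ equals $e^{12}-e^{56}$ in suitable adapted coframes, and \eqref{ERP} becomes
$$
\vp=e^{347}+dF .
$$
The forms $e^{347}$ and $e^{1256}=-\frac12F^2$ are globally defined and closed. As observed by Bryant, their kernels
$$
Q=\la e_1,e_2,e_5,e_6\ra,\qquad P=\la e_3,e_4,e_7\ra
$$
are therefore integrable. So there are local coordinates $(y,x)$ in which \eqref{split} holds. Comparing \eqref{dpsi} with $\tau\wedge\vp=3F\wedge dy^{123}$, we obtain
\begin{equation}\label{system}
d_x\Omega_a=0,\qquad \textstyle\sum_b d_x(h^{ab}\Omega_b)=0,\qquad \Delta_hF=3F .
\end{equation}
In particular, for each fixed $x$, the map $y\mapsto F(y,x)$ is a maximal spacelike immersion into $\HH^{3,2}$ with induced metric $h$. Let $X$ be a leaf of $Q$. It is complete in the induced metric $g_X$, because $M$ is complete.

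\emph{Step 1: $h$ does not depend on $x$.} The first two equations in \eqref{system} say that $(\Omega_a)$ is a torsion-free hypersymplectic structure on $X$. Complete ones are known to be hyperk\"ahler (see \cite[Section 4]{FY} and \cite[Section 5]{Li}), and we recall the argument.

Freeze $y$ in the coefficients of $\Omega_a$. Then $dy^{123}+\sum dy^a\wedge\Omega_a$ is a closed and coclosed $G_2$-structure, defined locally on $X\times\RR^3$. Its metric $g_X+\sum h_{ab}dy^ady^b$ is therefore Ricci-flat. By \eqref{KK}, $h$ is a harmonic map into the nonpositively curved space $\SL_3(\RR)/\SO(3)$, with metric $G=\tr((h^{-1}dh)^2)$, and $\Ric_X=\frac14h^*G\ge0$.

The function $f:=|dh|^2=4\scal_X$ is globally defined on $X$, and Bochner's formula gives
$$
\tfrac12\Delta f\ge\la\Ric_X,h^*G\ra=\tfrac14|h^*G|^2\ge\tfrac1{16}f^2 .
$$
On a complete manifold with $\Ric\ge0$, a nonnegative function with $\Delta f\ge f^2/8$ vanishes \cite{CY}. So $h$ is constant along $X$, and $\Ric_X=0$. The closed forms $\Omega_a$ now have a constant Gram matrix. Thus they form a hyperk\"ahler structure: they are parallel, and $W^+=0$.

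\emph{Step 2: $X$ is flat.} The form $F|_X$ is closed and anti-self-dual, and $|F|^2=2$. Lemma \ref{Goldberg}, applied with the opposite orientation, shows that $F|_X$ is parallel and $W^-=0$.

\emph{Step 3: the affine structure of the leaves does not depend on $y$.} Let $\II$ be the second fundamental form of $y\mapsto F(y,x)$. Taking the Hessian in the variables $y$, we have
\begin{equation}\label{Gauss}
(\Hess_hF)_{ab}=h_{ab}F+\II_{ab},\qquad \scal(h)=-6+|\II|^2,
\end{equation}
where $|\II|^2\ge0$ is computed with minus the metric of the normal bundle.

The $2$-forms $\II_{ab}$ are orthogonal to the $\Omega_c$, so they are anti-self-dual on $X$. They are closed on $X$, by \eqref{Gauss} and Step 1. Hence they are harmonic. As $X$ is flat, it follows that $\frac12\Delta_X|\II|^2=|\nabla^X\II|^2$. But $|\II|^2$ is constant on $X$, again by \eqref{Gauss} and Step 1. So the $\II_{ab}$ are parallel on $X$, and therefore so are the forms $\partial_{y^b}\Omega_a$.

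The metric $g_y$ of the leaf through $y$ is determined pointwise by $\mu$ and the $\Omega_a$. Thus $\partial_{y^b}g_y$ is parallel for $g_y$, and the Levi-Civita connection of $g_y$ is independent of $y$. We may therefore choose the coordinates $x$ to be affine on all leaves at once. In such coordinates, $F$ depends only on $y$.

\emph{Step 4: globalization.} Two such systems of coordinates $x$ differ by a constant affine map of determinant $1$. As $M$ is simply connected, they extend to a submersion $x:M\to\RR^4$ with $\ker dx=P$.

The vector fields in $Q$ dual to the $dx^i$ commute and have constant length along each leaf of $Q$, so they are complete. They generate an action of $\RR^4$ on $M$ for which $x$ is equivariant. Hence $M=L\times\RR^4$, where $L:=x^{-1}(0)$ is connected and complete. Finally, $F:L\to\HH^{3,2}$ is a maximal spacelike isometric immersion. By Section \ref{preli} it is an embedding, and $\vp=\vp_L$.
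\end{proof}

\section{Compact case}\label{compact-sec}

Let $M$ be a compact ERP manifold. By Theorem \ref{main} and Proposition \ref{equiv}, after scaling we have $M=\Pi\backslash(L\times\RR^4)$, where $\Pi\subset G_L\ltimes\RR^4$ is a discrete group of affine maps of $\RR^4$. Let $\Gamma\subset G_L$ be its linear part. The main point is to show that $\Gamma$ is discrete. The first step is the usual proof that harmonic flat bundles are semisimple (cf.\ \cite{C}).

\begin{lemma}\label{semisimple}
Every $\Gamma$-invariant subspace $W\subset\RR^4$ has a $\Gamma$-invariant complement.
\end{lemma}

\begin{proof}
Let $f(y):=\log\det(g_y|_W)$, computed in a fixed basis of $W$. Elements of $\Gamma$ change $f$ by constants. So $\nabla f$ descends to a vector field on $M$, whose divergence is $\Delta_Lf$.

By \eqref{Bryant}, $\Ric$ vanishes on the factor $\RR^4$. Hence \eqref{KK} gives
$$
\Delta_Lg_y=\textstyle\sum_a(\partial_ag_y)\,g_y^{-1}\,(\partial_ag_y)
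$$
in an orthonormal frame of $L$. At a given $y$, take a $g_y$-orthonormal basis of $\RR^4$ adapted to $W$, and write $\partial_ag_y=\left[\begin{smallmatrix}A_a&B_a\\B_a^t&C_a\end{smallmatrix}\right]$. Then
$$
\Delta_Lf=\textstyle\sum\tr(A_a^2+B_aB_a^t)-\sum\tr A_a^2=\sum|B_a|^2 .
$$
Integrating over $M$, we get $B_a=0$ everywhere. So the $g_y$-orthogonal complement of $W$ is independent of $y$, and hence it is $\Gamma$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
We adapt the classical argument of Bieberbach and Auslander. Let $H$ be the identity component of the closure of $\Gamma$, and let $\Pi_0$ be the normal subgroup of $\Pi$ of elements with linear part in $H$.

By the Zassenhaus lemma \cite[Theorem 8.16]{R}, the affine group has a neighbourhood $U$ of the identity such that $\Delta\cap U$ lies in a connected nilpotent Lie subgroup for every discrete subgroup $\Delta$. We may take $U=U_1\times U_2$, with $U_1\subset\GL_4(\RR)$ and $U_2\subset\RR^4$. Since $\Gamma\cap H$ is dense in the connected group $H$, it is generated by $\Gamma\cap H\cap U_1$. So $\Pi_0$ is generated by its elements with linear part in $U_1$. Any finite set of these is conjugated into $U$ by a homothety, and so it generates a nilpotent group of class at most $20$. Hence $\Pi_0$ is nilpotent.

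Let $W$ be the space of vectors fixed by $\Gamma\cap H$, which is $\Gamma$-invariant. By Lemma \ref{semisimple}, $\Gamma\cap H$ fixes no nonzero vector of $\RR^4/W$. A nilpotent group of affine maps whose linear part fixes no nonzero vector has a unique fixed point \cite[Section 1]{FGH}. Thus $\Pi_0$ has a unique fixed point in $\RR^4/W$, and by normality $\Pi$ fixes it too. In other words, $\Pi$ preserves an affine subspace $\mathcal A\subset\RR^4$ parallel to $W$.

The continuous function $(y,x)\mapsto\operatorname{dist}_{g_y}(x,\mathcal A)$ descends to $M$, so it is bounded. This forces $W=\RR^4$. Hence $H$ is trivial and $\Gamma$ is discrete.

It follows that $\Gamma$ acts properly discontinuously and cocompactly on $L$. The fibres of $M\to\Gamma\backslash L$ are compact, and they are finite quotients of $\RR^4/(\Pi\cap\RR^4)$. So $\Pi\cap\RR^4$ is a lattice. After conjugating in $\SL_4(\RR)$, it is $c\,\ZZ^4$, and then $\Gamma\subset\SL_4(\ZZ)$. The group $\Pi$ is torsion-free, because it acts freely and properly discontinuously on $\RR^7$. The elements of $\Gamma$ congruent to $I$ modulo $3$ form a torsion-free subgroup $\Gamma'$ of finite index. The corresponding finite cover of $M$ is a $T^4$-bundle over $\Gamma'\backslash L$.

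Conversely, a torsion-free $\Pi$ satisfying (i) and (ii) is discrete. It therefore acts properly, freely and cocompactly on $L\times\RR^4$, preserving $\vp_L$.
\end{proof}

\begin{corollary}\label{noBryant}
No compact $G_2$-structure is locally equivalent to Bryant's example \cite[Example 1]{B}.
\end{corollary}

\begin{proof}
Bryant's example is $\vp_L$ with $L$ totally geodesic \cite{Ba}, and this property is local by \eqref{Gauss}. So suppose that $L$ is totally geodesic and that $\Gamma\subset G_L\cap\SL_4(\ZZ)$ acts cocompactly on it.

The orthogonal complement of the span of $L$ is a negative $2$-plane. It is spanned by the real and imaginary parts of a $(2,0)$-form for a complex structure on $\RR^4$, unique up to sign. Passing to a subgroup of index at most $2$, we have $\Gamma\subset\mathrm U(1)\cdot\SL_2(\CC)$, and the image of $\Gamma$ in $\mathrm{PGL}_2(\CC)$ is a cocompact lattice.

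By Borel's density theorem, the real span of $\Gamma$ is the full algebra of complex $2\times2$ matrices. So its commutant in $\operatorname{End}(\RR^4)$ is $\CC$, and its commutant in $\operatorname{End}(\QQ^4)$ is an imaginary quadratic field $\FF$. Thus $\QQ^4=\FF^2$, and a finite-index subgroup of $\Gamma$ lies in $\GL_2(\mathcal O_\FF)$. This is impossible, since the Bianchi group $\mathrm{PGL}_2(\mathcal O_\FF)$ is discrete and not cocompact.
\end{proof}

\section{Inhomogeneous compact examples}\label{ex-sec}

To apply Theorem \ref{compact} we need subgroups of $\SL_4(\ZZ)$ acting cocompactly on some $L\in\mathcal M$. We obtain them from reflection groups in $\mathrm O(3,3)$. Reflection groups have been used to embed hyperbolic $3$-manifold groups in $\SL_4(\ZZ)$ before (see \cite{ADLM} and \cite{Le}). The following two results concern convex cocompactness in the sense of \cite{DGK}.

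\begin{enumerate}[(a)]
\item \cite[Theorem 4.6]{LM} Consider an irreducible symmetric $6\times6$ Cartan matrix of signature $(3,3)$. Suppose that no principal submatrix is of zero type, and that no two principal submatrices of negative type are orthogonal. Then its reflection group is $\HH^{3,2}$-convex cocompact.
\item \cite[Corollary 1.1]{SST} An $\HH^{3,2}$-convex cocompact representation of a word-hyperbolic group with boundary $S^2$ preserves $L\cup-L$ for some $L\in\mathcal M$, and acts on it properly and cocompactly.
\end{enumerate}

\begin{example}\label{Lambert}
Let $\mathsf W$ be the Coxeter group with generators $r_1,r_2,r_3,s_1,s_2,s_3$, in which each $r_is_i$ has order $3$, the products $r_1s_2$, $r_2s_3$, $r_3s_1$ have infinite order, and all other pairs of generators commute. This is the reflection group of a compact hyperbolic Lambert cube. So it is a cocompact lattice in the isometry group of hyperbolic $3$-space.

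For an integer $k\ge3$, consider the Cartan matrix
$$
A_k=\begin{bmatrix}2I&-B\\-B^t&2I\end{bmatrix},\qquad B=\begin{bmatrix}1&4&0\\0&1&4\\k&0&1\end{bmatrix}.
$$
The reflections in the basis vectors define a faithful representation $\rho_k:\mathsf W\to\mathrm O(A_k,\ZZ)$. Over $\QQ$, the form $A_k$ is equivalent to $2I\oplus(-\frac12N)$, where
$$
N=BB^t-4I=\begin{bmatrix}13&4&k\\4&13&4\\k&4&k^2-3\end{bmatrix},\qquad 35\det N=(70k+8)^2-153^2 .
$$

Write $(6+\sqrt{35})^n=p+q\sqrt{35}$ with $n>0$ odd. Then $p^2-35q^2=1$ and $p\equiv6\pmod{70}$. From now on we only consider the infinitely many integers
$$
k=(153p-8)/70=13,\ 1849,\ \dots,
$$
for which $\det N=(153q)^2$.

The upper left $2\times2$ block of $N$ is the Gram matrix of $v_1=(2,3,0)$ and $v_2=(2,0,3)$, and $|v_1\times v_2|^2=153$. Let $v$ be the vector in their rational span with $v\cdot v_1=k$ and $v\cdot v_2=4$. Comparing determinants, we see that $N$ is the Gram matrix of $v_1$, $v_2$ and $v+q\,v_1\times v_2$. Hence $A_k$ is rationally equivalent to $2I\oplus(-\frac12I)$, which is split of signature $(3,3)$. We may therefore identify $(\QQ^6,A_k)$ with $\Lambda^2(\QQ^4)^*$.

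The diagram of $\mathsf W$ is a hexagon whose labels alternate between $3$ and $\infty$. A connected principal submatrix of $A_k$ is of negative type if it contains an edge labelled $\infty$, and it is positive definite otherwise. Any two edges labelled $\infty$ are joined by an edge. So (a) and (b) apply, and $\rho_k(\mathsf W)$ acts properly and cocompactly on $L_k\cup-L_k$ for some $L_k\in\mathcal M$.

The map $\SL_4\to\SO(A_k)$ is an isogeny defined over $\QQ$. So the image of $\SL_4(\ZZ)$ is commensurable with $\mathrm O(A_k,\ZZ)$ \cite[\S8]{Bo}. Let $\Gamma_k$ consist of the elements of $G_{L_k}\cap\SL_4(\ZZ)$ which are congruent to $I$ modulo $3$ and whose image lies in $\rho_k(\mathsf W)$. It is torsion-free and maps isomorphically onto a finite-index subgroup of $\rho_k(\mathsf W)$. By Theorem \ref{compact},
$$
M_k:=(\Gamma_k\ltimes\ZZ^4)\backslash(L_k\times\RR^4,\vp_{L_k})
$$
is a compact ERP manifold. It is a $T^4$-bundle over $\Gamma_k\backslash L_k$. This closed aspherical $3$-manifold has the fundamental group of a closed hyperbolic one, so it admits a hyperbolic metric by geometrization.
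\end{example}

\begin{proof}[Proof of Theorem \ref{examples}]
The Lie algebra of $G_{L_k}$ is a $\rho_k(\mathsf W)$-invariant subspace of $\mathfrak{so}(3,3)\cong\Lambda^2\RR^6$. The representation $\rho_k$ is irreducible, because the diagram is connected and $A_k$ is nondegenerate. By Steinberg's theorem on exterior powers of reflection representations \cite[Ch.\ V, \S2, Exercise 3]{Bou}, $\Lambda^2\RR^6$ is irreducible too. Since $\SL_4(\RR)$ is transitive on $\HH^{3,2}$, it does not preserve $L_k$. So the Lie algebra is zero and $G_{L_k}$ is discrete.

By Proposition \ref{equiv}, $\vp_{L_k}$ is not homogeneous. A complete, simply connected, locally homogeneous structure is homogeneous, so $M_k$ is not locally homogeneous.

All the $\vp_{L_k}$ have $\scal=-9$. It remains to show that each orbit $\SL_4(\RR)\cdot L$ contains $L_k$ for only finitely many $k$. Suppose that it contains at least one, and let $\hat G$ be the stabilizer of $L\cup-L$ in $\mathrm O(3,3)$. This group is discrete and acts properly on $L\cup-L$. For each $k$ with $L_k$ in the orbit, $\hat G$ therefore contains a conjugate of $\rho_k(\mathsf W)$ with finite index.

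By Mostow rigidity, isomorphic finite-index subgroups of $\mathsf W$ have the same index. Applying this to the intersection of two of these conjugates, we see that they all have the same index in $\hat G$. The finitely generated group $\hat G$ has only finitely many subgroups of a given index. Moreover, $\operatorname{Out}(\mathsf W)$ is finite, again by Mostow rigidity. Hence these $\rho_k$ fall into finitely many conjugacy classes. Since $\tr\rho_k(r_3s_1)=k^2+2$, only finitely many $k$ occur.
\end{proof}

\end{document}
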